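\documentclass[a4paper,article]{memoir}
\usepackage{amsthm,amsmath,amssymb,amsfonts,hyperref}
\newcommand{\D}{\hskip 0.3mm \textup{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SU}{\textup{SU}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\Sp}{\textup{Sp}}
\newcommand{\Div}{\textup{div}}
\newcommand{\dist}{\textup{dist}}
\newcommand{\im}{\textup{Im}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\setlrmarginsandblock{3.2cm}{3.2cm}{*}
\checkandfixthelayout
\numberwithin{equation}{chapter}
\title{Shrinking solitons and stable type I singularities\\ for the $\SU(2)$ Yang-Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
A non-flat shrinking soliton of the Yang-Mills flow with structure group $\SU(2)$ is shown to exist on $\R^5$. Self-similar singularities therefore occur for every compact non-abelian group in every dimension $n>4$. It is also shown, with no symmetry assumption, that on every $\SU(2)$-bundle over a closed five-manifold a $C^1$-open set of initial connections, dense in the energy space, develops finitely many type I singularities at its maximal time.
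\end{abstract}

\chapter{Introduction}
This paper studies the Yang-Mills flow at its maximal time of existence in dimensions greater than four. We first fix the setting and recall what is known.

Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$. We choose an invariant inner product on $\mathfrak g$ such that, in each simple ideal, the copy of $\mathfrak{su}(2)$ belonging to a long root has an orthonormal basis with $[e_1,e_2]=e_3$, $[e_2,e_3]=e_1$ and $[e_3,e_1]=e_2$. All roots then have length at most one, whence
\begin{align}\label{bracket}
|[Y,Z]|\le |Y||Z|\qquad\text{for all }Y,Z\in\mathfrak g.
\end{align}
A \textit{connection} $A$ has \textit{curvature} $F_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j]$. We write $|F|^2=\sum_{i<j}|F_{ij}|^2$ and $(\iota_VF)_j=\sum_iV^iF_{ij}$. The basic instanton on $\R^4$ then has $\int|F|^2=16\pi^2$. A family of connections evolves by the \textit{Yang-Mills flow} if, in an orthonormal frame,
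\begin{align}\label{ymf}\tag{YMF}
\partial_tA_j=\sum_i\nabla_iF_{ij}.
\end{align}
In this case $(A,0)$ also evolves by the Yang-Mills-Higgs flow, for any representation and any potential $W(|u|^2)$. A smooth connection $B$ on $\R^n$ is a \textit{shrinking soliton} if
\begin{align*}
\sum_i\nabla_iF_{ij}=\frac12\sum_iy^iF_{ij}.
\end{align*}
In a radial gauge this says that $(-t)^{-1/2}B(y/\sqrt{-t})$ solves (\ref{ymf}) for $t<0$.

The flow on a closed four-manifold exists for all time by a theorem of Waldron \cite{Wal1}. In higher dimensions it may become singular in finite time, as shown by Naito \cite{Nai} and Grotowski \cite{Gro}. The main tool for studying the singularities is the monotonicity formula of Chen and Shen \cite{CS} and Hamilton \cite{Ham}. Afuni \cite{Afu} gave a local version of it for the Yang-Mills-Higgs flow, evaluated it on self-similar solutions, and proposed using it to describe the flow near its maximal time. Weinkove \cite{Wei} showed that singularities of \textit{type I}, at which $|F|\le C/(T-t)$, are modelled on shrinking solitons. General blow-up limits were studied by Kelleher and Streets \cite{KS2}.

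Much less is known about which singularities actually occur. Solitons were found by Gastel \cite{Gas} and Weinkove \cite{Wei}, who used symmetry to reduce the problem to an ordinary differential equation. To our knowledge, all examples so far have structure group $\SO(k)$ with $k\ge5$, and none is known for $\SU(2)$ or $\SU(3)$. Weinkove's soliton is stable under equivariant perturbations \cite{DS,GS}; see \cite{GW} for recent work on its mode stability in dimension five. There are also topological arguments that force blow-up without any symmetry (\cite{Nai}; see also \cite{DW} and the references therein), but these do not identify the singularity.

To state our results, we define for a connection on $\R^5$, a point $X$ and $\sigma>0$
\begin{align}\label{gauss}
\Phi(A;X,\sigma)=\frac{\sigma^2}{(4\pi\sigma)^{5/2}}\int_{\R^5}|F_A|^2\exp\left(-\frac{|y-X|^2}{4\sigma}\right)\D y,\qquad \Ent(A)=\sup_{X,\sigma}\Phi(A;X,\sigma).
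\end{align}
The number $\Ent(A)$ is the \textit{entropy} of $A$ (cf. \cite{CM,KS1}). The \textit{instanton string}, that is, the pull-back to $\R^5$ of the basic instanton, has entropy exactly $1$. On a closed Riemannian five-manifold we define $\Phi$ in the same way, using the Riemannian distance and a fixed cut-off function supported within the injectivity radius. For a smooth flow on $\left[0,T\right[$, the monotonicity formula shows that the \textit{Gaussian density}
\begin{align*}
\Theta(X)=\lim_{t\nearrow T}\Phi(A(t);X,T-t)
\end{align*}
exists. It is positive precisely on the \textit{singular set} $\Sigma$ of points near which the curvature is unbounded as $t\nearrow T$.

\begin{thm}\label{soliton}
There is a smooth non-flat shrinking soliton $B$ on $\R^5\times\SU(2)$ with $|F_B|\le C(1+|y|^2)^{-1}$ and $\Ent(B)<1$. Consequently, for every non-abelian $G$ and every $n\ge5$, there is a non-flat shrinking soliton of bounded curvature on $\R^n\times G$.
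\end{thm}

\begin{thm}\label{stable}
Suppose that $\mathfrak g$ has an ideal isomorphic to $\mathfrak{sp}(k)$ for some $k\ge1$, as is the case for $\SU(2)$, $\SO(3)$, $\SO(4)$ and $\SO(5)$. Let $P$ be any $G$-bundle over a closed Riemannian five-manifold. There is a set $\mathcal U$ of smooth connections on $P$, open in the $C^1$ topology and dense in the $W^{1,p}$ topology for all $p\in\left[1,\frac52\right[$, with the following property. The flow starting at any element of $\mathcal U$ has a finite maximal time $T$ and a finite non-empty singular set $\Sigma$, and
\begin{align*}
|F|(Y,t)\le\frac{C}{\dist(Y,\Sigma)^2+T-t}.
\end{align*}
At each point of $\Sigma$, every tangent flow is a smooth non-flat shrinking soliton.
\end{thm}

Both theorems rest on the following criterion, which holds for every $G$.

\begin{thm}\label{criterion}
Let $\{A(t)\}_{t\in\left[0,T\right[}$, $T<\infty$, be a smooth Yang-Mills flow over a closed Riemannian five-manifold, and suppose that $0<\Theta(X)<1$. Then
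\begin{align}\label{typeI}
|F|(Y,t)\le\frac{C}{\dist(Y,X)^2+T-t}
\end{align}
near $(X,T)$. Every sequence of parabolic blow-ups centred at $(X,T)$ has a subsequence that converges modulo gauge, smoothly on compact subsets of $\R^5\times\left]-\infty,0\right[$, to the flow of a non-flat shrinking soliton $B$. This soliton satisfies $\Ent(B)=\Theta(X)$ and $|F_B|\le C(1+|y|^2)^{-1}$.
\end{thm}

The main difficulty is to produce a singularity of density less than $1$. To this end we construct in \S\ref{cones} a connection of entropy less than $1$ which is flat near infinity and represents the generator of $\pi_4(\SU(2))=\mathbb Z/2$. It is an instanton string whose framing makes one full turn along the axis. To second order in the size of the instantons, such a twist only just fails to be compatible with the entropy bound. At fourth order, the attraction between the two ends of the string decides the matter in our favour. Theorem \ref{criterion} is proved in \S\ref{small} and the other two theorems in \S\ref{last}.

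Several ideas are borrowed. The use of the attraction between opposite charges to get below a compactness threshold is due to Taubes \cite{Tau} (see also \cite{SSU}). The topological argument for blow-up follows Chen and Ding \cite{CD} and Naito \cite{Nai}. The proof of Theorem \ref{criterion} is a dimension reduction in the manner of White \cite{Whi} and Lin and Wang \cite{LW}, combined with the sharp gap theorem of Gursky, Kelleher and Streets \cite{GKS}. Low entropy is used in a similar way for the mean curvature flow in \cite{BW}.

\chapter{Cones and twisted instanton strings}\label{cones}
Throughout this section $G=\SU(2)$ is the group of unit quaternions and $(e_1,e_2,e_3)=\frac12(\qi,\mathbf j,\mathbf k)$. A gauge transformation $w$ acts by $A\mapsto w^{-1}Aw+w^{-1}\D w$. Our aim is the following proposition.

\begin{prop}\label{datum}
There is a smooth connection $A^\sharp$ on $\R^5\times\SU(2)$ with $\Ent(A^\sharp)<1$ which equals $f^{-1}\D f$ on $\{|y|\ge1\}$. Here $f:\R^5\setminus\{0\}\to\SU(2)$ is smooth and homogeneous of degree zero, and $f|_{S^4}$ generates $\pi_4(\SU(2))$.
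\end{prop}

Write $y=(x,s)\in\mathbb H\times\R$, $r=|x|$ and $\hat x=x/r$, and put
\begin{align*}
\varpi=\D\hat x\cdot\hat x^{-1}=2\sum_{a=1}^3\vartheta^ae_a.
\end{align*}
The forms $\vartheta^a$ are orthogonal and of length $1/r$, and $\D\vartheta^1=2\vartheta^2\wedge\vartheta^3$ together with its cyclic permutations. Let $q=\lambda e^{\qi\varphi}$, with values in $\R+\R\qi$, and $\delta$, with values in $\R$, be smooth functions of $(r^2,s)$. On $\{x\ne0\}$ we define
\begin{align}\label{ansatz}
A[q,\delta]=-\frac{\bar q\,\varpi\,q-\im(\bar q\D q)+\delta r^2\varpi}{r^2+\lambda^2}.
\end{align}
Near a point of the axis $\{x=0\}$ at which $q\neq0$, the gauge transformation $w=e^{-\qi\varphi}\hat x$ turns this into
\begin{align}\label{regular}
\frac{\im(\bar x\D x)-\bar x\qi x\D\varphi-\delta\, w^{-1}\im(\D x\cdot\bar x)\,w}{r^2+\lambda^2},
\end{align}
which is Lipschitz across the axis. If $q$ is constant and $\delta=0$, this is the instanton string of thickness $\lambda$. Formulae (\ref{ansatz}) and (\ref{regular}) also show that, on compact sets where $r^2+\lambda^2>0$, convergence of $(q,\delta)$ in $C^2$ implies uniform convergence of $|F|$.

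For $\ell\ge0$ we set
\begin{align*}
\eps=\frac1{\cosh\ell},\qquad m=\tanh\ell,\qquad\delta=1-m,
\end{align*}
so that $m^2+\eps^2=1$. We shall compare the \textit{cone} $C_\ell=A[\eps s,\delta]$ with the \textit{twisted string} $T_\ell=A[\eps(s+\qi),\delta]$. Put
\begin{align*}
\tau=\frac{\lambda^2}{r^2+\lambda^2},\qquad\omega=\sin^2\varphi.
\end{align*}
Thus $\lambda^2=\eps^2s^2$ and $\omega=0$ for the cone, while $\lambda^2=\eps^2(1+s^2)$ and $\omega=(1+s^2)^{-1}$ for the twisted string.

\begin{lem}\label{density}
For both connections, wherever $\lambda\ne0$,
\begin{align*}
|F|^2=\frac{16\tau^2}{\lambda^4}\Big(P_0(\tau)+\eps^2\omega(12\tau^2-4\tau)+\eps^4\omega(k_1\tau+k_2\tau^2)\Big).
\end{align*}
Here $k_1$ and $k_2$ depend only on $(\ell,s)$ and are uniformly bounded, and
\begin{align*}
P_0(\tau)=3m^2\left(\delta^2+(2m\delta+\eps^2)\tau+2m^2\tau^2\right).
\end{align*}
\end{lem}
\begin{proof}
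The components of $A=\sum_aA^ae_a$ are $A^1=-\chi\vartheta^1+\alpha$ and $A^2+iA^3=-\phi(\vartheta^2+i\vartheta^3)$, where
\begin{align*}
\chi=2\big(\tau+\delta(1-\tau)\big),\qquad\phi=2\big(\tau e^{-2i\varphi}+\delta(1-\tau)\big),\qquad\alpha=2\tau\D\varphi.
\end{align*}
The structure equations give
\begin{align*}
F^1&=-\D\chi\wedge\vartheta^1+(|\phi|^2-2\chi)\vartheta^2\wedge\vartheta^3+\D\alpha,\\
F^2+iF^3&=-\big(\D\phi+i\alpha\phi+i\phi(2-\chi)\vartheta^1\big)\wedge(\vartheta^2+i\vartheta^3),
\end{align*}
whence
\begin{align}\label{reduced}
|F|^2=\frac{|\D\chi|^2+2|\D\phi+i\alpha\phi|^2}{r^2}+|\D\alpha|^2+\frac{(2\chi-|\phi|^2)^2+2|\phi|^2(2-\chi)^2}{r^4}.
\end{align}
Let $\kappa=\tau(1-\tau)$ and $N=|e^{-2i\varphi}-\delta|^2=m^2+4\delta\omega$. With $\gamma=\D\log(\lambda/r)$ we have $\D\tau=2\kappa\gamma$, and therefore
\begin{gather*}
\D\chi=4m\kappa\gamma,\qquad\D\phi+i\alpha\phi=4\kappa(e^{-2i\varphi}-\delta)(\gamma-i\D\varphi),\qquad|\D\alpha|=4\kappa|\varphi'|/r,\\
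2-\chi=2m(1-\tau),\qquad|\phi|^2=4\big(\tau+\delta^2(1-\tau)-N\kappa\big),\\
2\chi-|\phi|^2=4(1-\tau)(N\tau+\delta m).
\end{gather*}
Moreover, $(\lambda')^2=\eps^2(1-\omega)$ and $(\lambda\varphi')^2=\eps^2\omega$. Substitution in (\ref{reduced}) yields $|F|^2=16\lambda^{-4}\tau^2P$ with
\begin{align*}
P=(m^2+2N)\tau^2+(N\tau+\delta m)^2+2m^2\big(\tau+\delta^2(1-\tau)-N\kappa\big)+\eps^2\kappa(m^2+2N+\eps^2\omega).
\end{align*}
For $\omega=0$ this is $P_0$, and in general
\begin{align*}
P-P_0=4\delta\omega\Big(2\tau^2+2\tau(m^2\tau+\delta m)+4\delta\omega\tau^2-2m^2\kappa+2\eps^2\kappa\Big)+\eps^4\omega\kappa.
\end{align*}
The claim follows from $\delta=\frac12\eps^2+O(\eps^4)$.
\end{proof}

We next reduce the entropy to a one-dimensional integral. As a polynomial in $\tau$, the expression for $|F|^2$ has non-negative coefficients for every cone. The same is true for $T_\ell$ when $\ell$ is large, because the linear coefficient of $P$ is $(6-4\omega)\eps^2+O(\eps^4)$. In these cases $|F|^2$ is a non-increasing function of $r$ for each $s$. By the rearrangement inequality, the supremum in (\ref{gauss}) may be restricted to centres $X=(0,s_0)$ on the axis. For these,
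\begin{align}\label{slices}
\Phi=\int_\R\mathcal G(s)\,\frac{e^{-(s-s_0)^2/4\sigma}}{\sqrt{4\pi\sigma}}\D s,\qquad\mathcal G(s)=\frac1{16\pi^2}\int_{\mathbb H}|F|^2(x,s)\,e^{-r^2/4\sigma}\D x.
\end{align}
The term $16\lambda^{-4}\tau^k$ of $|F|^2$ contributes $J_k(\beta)$ to $\mathcal G$, where
\begin{align*}
\beta=\frac{\lambda^2}{4\sigma},\qquad J_k(\beta)=\int_0^\infty\frac{ze^{-\beta z}}{(1+z)^k}\D z.
\end{align*}
Hence $P_0$ contributes the non-increasing convex function
\begin{align*}
g(\beta)=3m^2\left(\delta^2J_2+(2m\delta+\eps^2)J_3+2m^2J_4\right)(\beta).
\end{align*}

\begin{lem}\label{conelem}
The entropy $\Ent(C_\ell)$ is an increasing function of $\ell\ge0$. There is $c>0$ such that $\Ent(C_\ell)\le1-c\eps^4$ for $\ell\ge1$.
\end{lem}
\begin{proof}
For the cone, $\mathcal G(s)=g(\eps^2s^2/4\sigma)$ is a non-increasing function of $|s|$, so (\ref{slices}) is largest at $s_0=0$. Since $C_\ell$ is pulled back from $S^4$, the value there is $(32\pi^2)^{-1}\int_{S^4}|F|^2$ for every $\sigma$.

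Use the conformal coordinate $\xi$ on $S^4$ defined by $s/r=\sinh\xi$. Then $C_\ell=-(2-h)\sum_a\vartheta^ae_a$ with
\begin{align*}
h=\frac{\sinh2\ell}{\cosh^2\ell+\sinh^2\xi}=\tanh(\xi+\ell)-\tanh(\xi-\ell),
\end{align*}
and
\begin{align*}
\Ent(C_\ell)=\frac3{16}\int_\R\left(h_\xi^2+h^2(2-h)^2\right)\D\xi.
\end{align*}
This tends to $2\cdot\frac3{16}\cdot\frac83=1$ as $\ell\to\infty$. Put $a_\pm=\tanh(\xi\pm\ell)$. We have $h_{\xi\xi}=2h(h^2+3a_+a_--1)$ and $1-a_+a_-=h\coth2\ell$, so that
\begin{align*}
-h_{\xi\xi}+2h(h-1)(h-2)=6(\coth2\ell-1)h^2.
\end{align*}
Consequently,
\begin{align*}
\frac{\D}{\D\ell}\Ent(C_\ell)=\frac94(\coth2\ell-1)\int_\R h^2\,\partial_\ell h\D\xi.
\end{align*}
As $\partial_\ell h=2-a_+^2-a_-^2>0$, this is positive, and it is at least $ce^{-4\ell}$ for $\ell\ge1$. Integration over $\left[\ell,\infty\right[$ gives the claim.
\end{proof}

\begin{lem}\label{twistlem}
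For large $\ell$, $\Ent(T_\ell)\le\Ent(C_\ell)+C\eps^5$. In particular, $\Ent(T_\ell)<1$ for large $\ell$.
\end{lem}
\begin{proof}
The derivative of $4z^2(1+z)^{-3}$ is $12z(1+z)^{-4}-4z(1+z)^{-3}$, so an integration by parts gives $12J_4-4J_3=4\beta|J_3'|$. By Lemma \ref{density}, the twisted string therefore has
\begin{align*}
\mathcal G(s)\le g(\beta)+4\eps^2\omega\beta|J_3'(\beta)|+C\eps^4\omega J_3(\beta),\qquad\beta=\frac{\eps^2(1+s^2)}{4\sigma}.
\end{align*}
Now $(1-\omega)\beta=\eps^2s^2/4\sigma$, and convexity gives $g(\beta)\le g((1-\omega)\beta)-\omega\beta|g'(\beta)|$. For large $\ell$ we also have $|g'|\ge5\eps^2|J_3'|+5|J_4'|$. Hence
\begin{align}\label{compare}
\mathcal G(s)\le g\left(\frac{\eps^2s^2}{4\sigma}\right)+\omega\Big(C\eps^4J_3(\beta)-5\beta|J_4'(\beta)|\Big).
\end{align}
The first term on the right is the function $\mathcal G$ of the cone, and contributes at most $\Ent(C_\ell)$ to (\ref{slices}).

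To estimate the second term, note that $J_3(0)=\frac12$ and $|J_4'(0)|=\frac13$, while $J_3\sim\beta^{-2}$ and $|J_4'|\sim2\beta^{-3}$ as $\beta\to\infty$. Thus $\beta|J_4'|\ge c\min\{\beta,1\}J_3$. Since $\beta\ge\eps^2/4\sigma$, the second term of (\ref{compare}) is negative for all $s$ if $\sigma\le c'\eps^{-2}$, where $c'>0$ is a small constant. If $\sigma>c'\eps^{-2}$, it contributes at most $C\eps^4\sigma^{-1/2}\int_\R\omega\D s\le C\eps^5$ to (\ref{slices}). The last assertion follows from Lemma \ref{conelem}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{datum}]
Fix $\ell_0$ with $\Ent(T_{\ell_0})<1$. We flatten $T_{\ell_0}$ near infinity by moving slowly through the family of cones. Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $\left]-\infty,1\right]$ and to $0$ on $\left[2,\infty\right[$. For $L\ge1$ put $\zeta_L(y)=\zeta(L^{-1}\log|y|)$ and
\begin{align*}
q_L=\frac{s+\qi\zeta_L}{\cosh(\ell_0\zeta_L)},\qquad\delta_L=1-\tanh(\ell_0\zeta_L),\qquad A_L=A[q_L,\delta_L].
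\end{align*}
Then $q_L$ does not vanish on the axis. We have $A_L=T_{\ell_0}$ for $|y|\le e^L$ and $A_L=-\varpi$ for $|y|\ge e^{2L}$.

The pull-back of $A_L$ by $y\mapsto Ry$ is $A[q_L(R\,\cdot)/R,\delta_L(R\,\cdot)]$. If $L,R\to\infty$, then along a subsequence these two functions converge smoothly away from the origin to those defining a cone $C_\ell$ with $\ell\in[0,\ell_0]$. In particular, $|F_{A_L}|\le C(1+|y|)^{-2}$ for large $L$, with $C$ independent of $L$.

Take any centres $X_L$ and scales $\sigma_L$, put $R_L=1+|X_L|+\sqrt{\sigma_L}$, and pass to a subsequence. If $\sqrt{\sigma_L}/R_L\to0$, the curvature bound gives $\Phi(A_L;X_L,\sigma_L)\to0$. Otherwise we rescale by $R_L$ and use dominated convergence, which applies because $|y|^{-4}$ is locally integrable on $\R^5$. The limit is a Gaussian integral of $T_{\ell_0}$ if $R_L$ is bounded, and of a cone $C_\ell$ with $\ell\le\ell_0$ if $R_L\to\infty$. By Lemma \ref{conelem},
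\begin{align*}
\limsup_{L\to\infty}\Ent(A_L)\le\max\{\Ent(T_{\ell_0}),\Ent(C_{\ell_0})\}<1.
\end{align*}
Fix $L$ with $\Ent(A_L)<1$.

Let $\varphi_0(s)\in[0,\pi]$ be the argument of $q_L$ at the point $(0,s)$. It equals $\pi$ for $s\le-e^{2L}$ and $0$ for $s\ge e^{2L}$. Apply the gauge transformation $w_0=e^{-\qi\varphi_0(s)}\hat x$ to $A_L$. Near the axis, $w^{-1}w_0=\hat x^{-1}e^{\qi(\varphi-\varphi_0)}\hat x$ is smooth, since $\varphi-\varphi_0$ is $r^2$ times a smooth function of $(r^2,s)$. By (\ref{regular}) we thus obtain a locally Lipschitz connection on $\R^5\times\SU(2)$. For $|y|>e^{2L}$ it equals $f^{-1}\D f$, where
\begin{align*}
f=\hat x^{-1}w_0=\cos\varphi_0(s)-\sin\varphi_0(s)\,\hat x^{-1}\qi\hat x.
\end{align*}
On a large sphere, $f$ is homotopic to the suspension of the Hopf map $\hat x\mapsto\hat x^{-1}\qi\hat x$, up to a reflection. It therefore generates $\pi_4(S^3)$.

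Finally, mollify the connection on a large ball. The curvatures stay uniformly bounded and supported in a fixed ball, and they converge in $L^2$. Hence $\Phi\le C\sigma^2$ for all of them, and $\Phi$ converges uniformly in $X$ and in $\sigma\ge\sigma_1$ for any $\sigma_1>0$. The entropy thus remains below $1$. Outside a ball, $f$ is homotopic to a map homogeneous of degree zero, so a further gauge transformation and a dilation give the stated form.
\end{proof}

\chapter{Singularities of small density}\label{small}
Let $\{A(t)\}_{t\in\left[0,T\right[}$ be a smooth flow over a closed Riemannian five-manifold $M$, with $\int_M|F_{A(0)}|^2\le E$. We use two known results \cite{CS,Ham}; see \cite[Theorem 2.1 and Lemma 2.2]{Wal2}. The constants in them may depend on $M$, $G$ and $E$.

\begin{enumerate}
\item[(M)] \textit{Monotonicity.} There are $\sigma_0,C>0$ such that, for $0\le s\le t<T$ and $\sigma+s\le\sigma_0$,
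\begin{align*}
\Phi(A(t);X,\sigma)\le e^{C\sqrt{\sigma+s}}\,\Phi(A(t-s);X,\sigma+s)+Cs.
\end{align*}
\item[(R)] \textit{$\eps$-regularity.} For each $E_0$ there are $\eps_0,\theta,\sigma_0,C>0$ with the following property. Let $t_0\le T$ and $\sigma\le\min\{\sigma_0,t_0\}$. Suppose that $\Phi(A(t);Y,\sigma')\le E_0$ for all $Y\in M$, $t\in\left[t_0-\sigma,t_0\right[$ and $\sigma'\le4\sigma$. If $\Phi(A(t_0-\sigma);X,\sigma)<\eps_0$, then
\begin{align*}
|F|^2\le\frac{C}{\sigma^2}\sup_{t\in\left[t_0-\sigma,t_0\right[}\Phi(A(t);X,\sigma)\qquad\text{on }B_{\theta\sqrt\sigma}(X)\times\left[t_0-\theta^2\sigma,t_0\right[.
\end{align*}
\end{enumerate}
A curvature bound on a parabolic cylinder bounds all covariant derivatives of $F$ at later interior points. By Uhlenbeck's theorem \cite{Uhl1}, a sequence of flows with locally bounded curvature thus has a subsequence converging smoothly modulo time-independent gauge transformations (see \cite{Wei,Wal2}).

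We also need the local energy and stress-energy identities. For a compactly supported function $\psi$ of the space variable and a compactly supported vector field $V$, they read
\begin{gather}
\frac{\D}{\D t}\int\psi|F|^2=-2\int\Big(\psi|\partial_tA|^2+\langle\partial_tA,\iota_{\nabla\psi}F\rangle\Big),\label{energy}\\
\int\Big(|F|^2\,\Div\,V-2\sum_{i,j,k}\nabla_iV_j\langle F_{ik},F_{jk}\rangle\Big)=2\int\langle\partial_tA,\iota_VF\rangle.\label{stress}
\end{gather}
Both follow from (\ref{ymf}) by integration by parts, the second with the help of the Bianchi identity.

We first treat static solutions. The next lemma is known, and we recall its proof to confirm the constant in our normalisation.

\begin{lem}[\cite{GKS}]\label{gap}
For a Yang-Mills connection on a $G$-bundle over $S^4$, each of $\int|F^+|^2$ and $\int|F^-|^2$ is either zero or at least $16\pi^2$.
\end{lem}
\begin{proof}
Let $Z_1,Z_2,Z_3\in\mathfrak g$ be the components of $F^+$ in a standard basis of self-dual forms, so that $|F^+|^2=2\sum_a|Z_a|^2$. By (\ref{bracket}), the Bochner formula on the unit sphere gives
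\begin{align*}
\tfrac12\Delta|F^+|^2\ge|\nabla F^+|^2+4|F^+|^2-24|\langle[Z_1,Z_2],Z_3\rangle|\ge|\nabla F^+|^2+4|F^+|^2-\tfrac4{\sqrt6}|F^+|^3.
\end{align*}
By the refined Kato inequality $|\nabla F^+|^2\ge\frac32|\nabla|F^+||^2$, the function $v=|F^+|^{1/2}$ is a weak solution of $\Delta v\ge2v-\frac2{\sqrt6}v^3$. The sharp Sobolev inequality
\begin{align*}
\int|\nabla v|^2+2v^2\ge2\left(\frac{8\pi^2}3\int v^4\right)^{1/2}
\end{align*}
then shows that $v\equiv0$ or $\int v^4\ge16\pi^2$. The same argument applies to $F^-$.
\end{proof}

\begin{lem}\label{liouville}
A smooth Yang-Mills connection $B$ on $\R^5$ with $\Ent(B)<1$ is flat.
\end{lem}
\begin{proof}
By Price's formula \cite{Pri},
\begin{align*}
\frac{\D}{\D r}\left(\frac1r\int_{B_r}|F|^2\right)=\frac2{r^3}\int_{\partial B_r}|\iota_yF|^2.
\end{align*}
The quantity in brackets is bounded because the entropy is finite, so it increases to a limit $e_\infty$. Let $B^k(y)=R_kB(R_ky)$ with $R_k\to\infty$, and denote its curvature by $F^k$. Then $\iota_yF^k\to0$ in $L^2_{\textup{loc}}(\R^5\setminus\{0\})$, and we may assume that $|F^k|^2\D y$ converges weakly to a measure $\mu$. Taking $V=\psi y$ in (\ref{stress}) gives $\int(\psi+y\cdot\nabla\psi)\D\mu=0$ for all $\psi\in C_0^\infty(\R^5\setminus\{0\})$. Thus $\mu$ is homogeneous of degree one, and the set $S$ of points at which $\mu$ has positive one-dimensional density is invariant under dilations. Away from $S$ the curvatures $F^k$ are locally bounded \cite{Nak}.

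Suppose that $S$ contains a point other than the origin. Then it contains a ray. By a theorem of Tian \cite[\S3 and Proposition 4.1.1]{Tia}, at $\mathcal H^1$-almost every point of $S$, suitable rescalings of a subsequence of the $B^k$ converge smoothly to the pull-back of a non-flat Yang-Mills connection $B'$ on $\R^4$. This limit has entropy $(16\pi^2)^{-1}\int_{\R^4}|F_{B'}|^2$, which is at most $\Ent(B)<1$ by Fatou's lemma. Since $B'$ extends to $S^4$ \cite{Uhl2}, this contradicts Lemma \ref{gap}.

Hence a subsequence of the $B^k$ converges smoothly modulo gauge away from the origin. The limit satisfies $\iota_yF=0$, so it is the pull-back of a Yang-Mills connection on $S^4$, whose energy is $e_\infty$. Its Gaussian integral about the origin is $e_\infty/32\pi^2$, whence $e_\infty<32\pi^2$. On the other hand, $B^k$ is smooth on the unit ball, so Stokes' theorem gives $\int_{S^4}\langle F^k\wedge F^k\rangle=0$. The limit therefore satisfies $\int|F^+|^2=\int|F^-|^2<16\pi^2$. By Lemma \ref{gap}, $e_\infty=0$, and so $B$ is flat.
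\end{proof}

\begin{rmk}
The instanton string shows that the constant $1$ in Lemma \ref{liouville} is sharp. Smoothness is essential, since the cone over the basic instanton on $S^4$ is a singular Yang-Mills connection of entropy $\frac12$.
\end{rmk}

We now fix $X\in M$ and $\Lambda$ with $\Theta(X)<\Lambda<1$. Apply (M) with $t-s$ equal to a fixed time close to $T$. Since the flow is smooth at that time, we find that
\begin{align}\label{lambda}
\Phi(A(t);Y,\sigma)\le\Lambda\qquad\text{for all }(Y,t,\sigma)\text{ close to }(X,T,0).
\end{align}
In the same way, the bound by some $E_0$ required in (R) holds for all late times and small scales.

A \textit{blow-up sequence} is a sequence $A_i$ of parabolic rescalings of the flow, by lengths $r_i\to0$, about points $(X_i,t_i)\to(X,T)$ with $t_i\le T$. We use normal coordinates about $X_i$. The $A_i$ are then flows on domains exhausting $\R^5\times\left]-\infty,0\right[$, with respect to metrics converging smoothly to the Euclidean one. We write $F_i$ for their curvatures and $\Phi_i(y,t,\sigma)=\Phi(A(t_i+r_i^2t);\exp_{X_i}(r_iy),r_i^2\sigma)$. The bound on $\Phi$ gives the Morrey estimate
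\begin{align}\label{morrey}
\int_{B_\varrho(y)}|F_i(t)|^2\le C\varrho.
\end{align}
In particular, the tails of all Gaussian integrals are uniformly small. By (\ref{lambda}), every smooth limit of time slices of a blow-up sequence has entropy at most $\Lambda$. We call a blow-up sequence \textit{self-similar of density} $\Theta_0$ if $\Phi_i(0,-\sigma,\sigma)\to\Theta_0$ for every $\sigma>0$.

\begin{prop}\label{compact}
The curvatures of a self-similar blow-up sequence are locally bounded on $\R^5\times\left]-\infty,0\right[$. A subsequence converges smoothly modulo gauge to the flow of a shrinking soliton $B$ with $\Phi(B;0,1)=\Theta_0$.
\end{prop}
\begin{proof}
\textit{Step 1: approximate self-similarity.} Put
\begin{align*}
\Gamma=\frac{t^2}{(-4\pi t)^{5/2}}e^{|y|^2/4t},\qquad\mathcal S_i=\partial_tA_i+\frac1{2t}\iota_yF_i,
\end{align*}
and let $\phi(y,t)=\psi(y/\sqrt{-t})$ with $\psi\in C_0^\infty(\R^5)$. Combining (\ref{energy}) with (\ref{stress}) for $V=\phi\Gamma y/2t$, we obtain the localised monotonicity formula (cf. the proof of \cite[Lemma 3.1]{Afu})
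\begin{align}\label{localmon}
\frac{\D}{\D t}\int\phi\Gamma|F_i|^2=-2\int\Gamma\Big(\phi|\mathcal S_i|^2+\langle\mathcal S_i,\iota_{\nabla\phi}F_i\rangle\Big)+o(1).
\end{align}
The error comes from the metric. By (\ref{morrey}), it tends to zero as $i\to\infty$, locally uniformly in $t$.

Let $\psi$ be the square of a cut-off function equal to $1$ on $B_R$ and supported in $B_{2R}$. Integrate (\ref{localmon}) over a compact time interval and apply Young's inequality to the second term on the right. As $i\to\infty$ and then $R\to\infty$, both boundary terms tend to $\Theta_0$, and the remaining cut-off term tends to zero by (\ref{morrey}). Hence $\mathcal S_i\to0$ in $L^2_{\textup{loc}}(\R^5\times\left]-\infty,0\right[)$. Returning to (\ref{localmon}) with arbitrary $\psi$, we conclude that
\begin{align}\label{transport}
\int\phi\Gamma|F_i|^2(y,t)\D y-\int\phi\Gamma|F_i|^2(y,t')\D y\longrightarrow0,
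\end{align}
locally uniformly in $t,t'<0$.

\textit{Step 2: a curvature bound at a good time.} Fix $R>0$. By the weak-type estimate for the maximal function in time, for large $i$ there is $t_i^*\in[-2,-1]$ with
\begin{align*}
\int_{t_i^*-\sigma}^{t_i^*}\int_{B_{R+2}}|\mathcal S_i|^2\le\sigma\qquad\text{for all }\sigma\in\left]0,1\right].
\end{align*}
Together with (\ref{morrey}), this gives
\begin{align}\label{goodtime}
\int_{t_i^*-\sigma}^{t_i^*}\int_{B_{R+2}}|\partial_tA_i|^2\le C_R\,\sigma\qquad\text{for all }\sigma\in\left]0,1\right].
\end{align}
We claim that $\sup_{B_R}|F_i(t_i^*)|$ is bounded.

Let $\varrho_i(z)$ be the largest $\varrho\le1$ such that $|F_i|\le\varrho^{-2}$ on $B_\varrho(z)\times[t_i^*-\varrho^2,t_i^*]$. This is a positive Lipschitz function of $z$. If the claim fails, then along a subsequence the maximum $K_i$ of $(R+1-|z|)/\varrho_i(z)$ over $\overline{B_{R+1}}$ tends to infinity. Let it be attained at $z_i$, and rescale about $(z_i,t_i^*)$ by the length $\varrho_i(z_i)$. We obtain a new blow-up sequence $\tilde A_i$ with $|\tilde F_i|\le4$ on $B_{K_i/2}\times[-\frac14,0]$. By (\ref{goodtime}), for every fixed $K$,
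\begin{align}\label{static}
\int_{-K}^0\int_{B_K}|\partial_t\tilde A_i|^2\le C_RK\varrho_i(z_i)\longrightarrow0.
\end{align}
A subsequence of the $\tilde A_i(0)$ therefore converges smoothly to a Yang-Mills connection on $\R^5$ of entropy at most $\Lambda$. By Lemma \ref{liouville}, this connection is flat.

It now follows from (\ref{energy}), (\ref{morrey}) and (\ref{static}) that $\int_{B_K}|\tilde F_i(t)|^2\to0$ uniformly for $t\in[-K,0]$, for every $K$. Hence $\sup_{t\in[-\sigma,0]}\tilde\Phi_i(0,t,\sigma)\to0$ for every $\sigma$. Applying (R) with $\theta\sqrt\sigma=2$, we find that $\tilde F_i\to0$ uniformly on $B_2\times[-4,0]$. This contradicts the maximality of $\varrho_i(z_i)$ and proves the claim.

\textit{Step 3: all times.} Apply (\ref{transport}) with $t'=t_i^*$, where $R$ is as large as we please. It shows that every weak limit of the measures $|F_i(t)|^2\D y$ has a density which is bounded locally uniformly in $(y,t)$. With (\ref{morrey}), this gives
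\begin{align*}
\lim_{\sigma\searrow0}\limsup_{i\to\infty}\Phi_i(y,t,\sigma)=0,
\end{align*}
locally uniformly on $\R^5\times\left]-\infty,0\right[$. By (R), the curvatures are locally bounded.

A subsequence thus converges smoothly to a flow $B(t)$ satisfying
\begin{align}\label{selfsim}
2t\,\partial_tB+\iota_yF=0.
\end{align}
Put $B(-1)$ in radial gauge. By (\ref{selfsim}), $B(t)$ is then in radial gauge for all $t$ and equals $(-t)^{-1/2}B(y/\sqrt{-t},-1)$. The value of the Gaussian integral follows from (\ref{morrey}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that (\ref{typeI}) fails. Then there are $(Y_i,s_i)\to(X,T)$ with $r_i^2|F|(Y_i,s_i)\to\infty$, where $r_i^2=\dist(Y_i,X)^2+T-s_i$. The blow-up sequence $A_i$ about $(X,T)$ with scales $r_i$ is self-similar of density $\Theta(X)$. We may assume that it converges to a flow $B(t)$ as in Proposition \ref{compact}, and that the rescaled points $(Y_i,s_i)$ converge to $(y_0,t_0)$ with $|y_0|^2-t_0=1$. The curvature bound in the proposition forces $t_0=0$, so $|y_0|=1$.

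By (R), $\Phi(B(-\sigma);y_0,\sigma)\ge\eps_0$ for every $\sigma>0$. By (M), this quantity is non-decreasing in $\sigma$, so it has a limit $\Theta_0\ge\eps_0$ as $\sigma\searrow0$. Choose $\varrho_k\to0$, and let $B^k$ be the rescaling of $B$ about $(y_0,0)$ by $\varrho_k$. If $i(k)$ grows fast enough, the corresponding rescalings of $A_{i(k)}$ form a self-similar blow-up sequence of density $\Theta_0$, whose difference from $B^k$ tends to zero smoothly on compact sets. By Proposition \ref{compact}, a subsequence of the $B^k$ converges to the flow of a non-flat soliton $B'$. Equation (\ref{selfsim}) for $B$ becomes
\begin{align*}
\iota_{y_0}F_{B^k}=-\varrho_k\left(2t\,\partial_tB^k+\iota_yF_{B^k}\right),
\end{align*}
so $\iota_{y_0}F_{B'}=0$.

Let $y'$ be the component of $y$ orthogonal to $y_0$. We apply (\ref{stress}) to $B'$ at time $-1$ with $V=y'e^{-|y|^2/4}$, which is permitted by (\ref{morrey}). Since $\partial_tB'=\frac12\iota_{y'}F$ at that time, we get
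\begin{align*}
\int\left(\left(4-\tfrac12|y'|^2\right)|F|^2-4|F|^2+|\iota_{y'}F|^2\right)e^{-|y|^2/4}=\int|\iota_{y'}F|^2e^{-|y|^2/4}.
\end{align*}
Hence $B'$ is flat. This contradiction proves (\ref{typeI}).

Every blow-up sequence centred at $(X,T)$ is self-similar of density $\Theta(X)>0$, so Proposition \ref{compact} gives the asserted convergence to a non-flat soliton $B$. The decay of its curvature follows from (\ref{typeI}). Finally, $\Theta(X)=\Phi(B;0,1)\le\Ent(B)\le\Lambda$ for every $\Lambda\in\left]\Theta(X),1\right[$.
\end{proof}

\chapter{Stable singularities and solitons}\label{last}
We begin by attaching a homotopy class to connections of small curvature. Let $a$ be a connection on $S^4\times G$ with $|F_a|\le\eta$, where $\eta$ is small. Choose radial gauges on two caps overlapping in a band about the equator. The transition function has gradient $O(\eta)$ and is thus within $O(\eta)$ of a constant. Patching the two gauges gives a map $v:S^4\to G$ with $|a-v^{-1}\D v|\le C\eta$. For two such maps $v$ and $v'$ we have $|\D(v'v^{-1})|\le C\eta$, so they are homotopic. The resulting class in $\pi_4(G)$ will be called the \textit{twist} of $a$. It is constant along continuous families of connections of small curvature. It vanishes if $a$ extends over the unit ball with small curvature, as a radial gauge on the ball shows.

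\begin{proof}[Proof of Theorem \ref{stable}]
The standard inclusion $\SU(2)=\Sp(1)\subset\Sp(k)$ corresponds to a long root. It induces an isomorphism on $\pi_4$, by the fibrations $\Sp(j-1)\to\Sp(j)\to S^{4j-1}$. By hypothesis, $\Sp(k)$ is a factor of the universal cover of $G$. We may therefore regard $A^\sharp$ as a $G$-connection with the same entropy, and $f|_{S^4}$ is non-trivial in $\pi_4(G)$.

\textit{Step 1: the initial data.} Let $A_*$ be any smooth connection on $P$. Choose normal coordinates $y$ about a point $o$ and a trivialisation of $P$ near $o$. Let $\psi$ be a cut-off function equal to $1$ on $B_1$ and supported in $B_2$. For small $0<\rho<b$, put
\begin{align*}
A_{b,\rho}=\psi(y/b)\,\rho^{-1}A^\sharp(y/\rho)+(1-\psi(y/b))A_*.
\end{align*}
The difference $A_{b,\rho}-A_*$ is supported in $B_{2b}$. It is $O(|y|^{-1})$ and its gradient is $O(|y|^{-2})$. For $p<\frac52$ it thus tends to zero in $W^{1,p}$ as $b\to0$, uniformly in $\rho$. It therefore suffices to fix $b$ and to show that, for small $\rho$, all connections in a $C^1$-neighbourhood of $A_{b,\rho}$ have the stated property. The union of these neighbourhoods is then the set $\mathcal U$.

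Outside $B_\rho$, the curvature of $A_{b,\rho}$ vanishes on $B_b$ and does not depend on $\rho$ elsewhere, so it is bounded uniformly in $\rho$. The energy in $B_\rho$ is $O(\rho)$. Consider the contribution of $B_\rho$ to $\Phi(A_{b,\rho};X,\sigma)$. If $\dist(X,o)\le\sqrt\rho$, comparison with the Euclidean metric bounds it by $\Ent(A^\sharp)+O(\rho)$. Otherwise it is at most $C\rho\sigma^{-1/2}e^{-\rho/16\sigma}\le C\sqrt\rho$. The rest of $M$ contributes $O(\sigma^2)$.

Fix $\Lambda_0\in\left]\Ent(A^\sharp),1\right[$. Let $R>0$ be small, and then let $\rho\le R^3$ be small. With a constant $K$ independent of $R$ and $\rho$, every $A_0$ in a $C^1$-neighbourhood of $A_{b,\rho}$ satisfies:
\begin{enumerate}
\item[(i)] $\Phi(A_0;X,\sigma)\le\Lambda_0$ for all $X\in M$ and $\sigma\le3R^2$;
\item[(ii)] $|F_{A_0}|\le K$ outside $B_\rho$, and $\int_{B_\rho}|F_{A_0}|^2\le K\rho$;
\item[(iii)] $|A_0-f^{-1}\D f|\le1$ on $\partial B_R$.
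\end{enumerate}
Let $\{A(t)\}_{t\in\left[0,T\right[}$ be the maximal smooth flow starting at $A_0$. By (ii), its energy is bounded independently of $R$ and $\rho$, and so are the constants below. If $R$ is small, (i) and (M) give
\begin{align}\label{below}
\Phi(A(t);X,\sigma)\le e^{CR}\Lambda_0+CR^2<1\qquad\text{whenever }t<T\text{ and }t+\sigma\le3R^2.
\end{align}

\textit{Step 2: $T\le R^2$.} Suppose that $T>R^2$. Let $U=B_{2R}\setminus\overline{B_{R/2}}$, and consider points
\begin{align*}
(X,t)\in\left(U\times\left]0,R^2\right]\right)\cup\left(M\times\{R^2\}\right).
\end{align*}
For $\sigma\in[t,\frac32t]$, condition (ii) and $\rho\le R^3$ give
\begin{align*}
\Phi(A_0;X,\sigma)\le C\sigma^2+\frac{C\rho}{\sqrt\sigma}\exp\left(-\frac{\dist(X,B_\rho)^2}{4\sigma}\right)\le Ct.
\end{align*}
By (M), it follows that $\Phi(A(t');X,t/2)\le Ct$ for $t'\in[t/2,t]$. In view of (\ref{below}), we may apply (R) with $E_0=1$ and $\sigma=t/2$, which yields
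\begin{align}\label{sqrtbound}
|F|(X,t)\le Ct^{-1/2}.
\end{align}

The Bochner formula and (\ref{sqrtbound}) show that $(\partial_t-\Delta)|F|\le C_1t^{-1/2}|F|$ weakly on $U\times\left]0,R^2\right]$. Hence $v=\max\{e^{-2C_1\sqrt t}|F|-K,0\}$ is a subsolution of the heat equation there. It vanishes at $t=0$, and so remains a subsolution when extended by zero to negative times. The parabolic mean value inequality and (\ref{sqrtbound}) give
\begin{align*}
\sup_{\partial B_R\times[0,R^2]}v\le\frac C{R^7}\int_0^{R^2}\int_Uv\le\frac CR.
\end{align*}
Altogether, $R^2|F|\le CR$ both on $\partial B_R\times[0,R^2]$ and on $B_R\times\{R^2\}$.

After scaling $B_R$ to unit size, the twist of $A(t)|_{\partial B_R}$ is therefore defined for all $t\in[0,R^2]$, provided that $R$ is small. It is independent of $t$ and vanishes for $t=R^2$. By (iii), however, it is the non-trivial class of $f$ for $t=0$. This contradiction shows that $T\le R^2$.

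\textit{Step 3: the singularities.} A flow of bounded curvature can be continued, so the closed set $\Sigma$ is not empty. By Step 2 and (\ref{below}), $\Theta<1$ everywhere on $M$. Theorem \ref{criterion} thus applies at each point of $\Sigma$, and (\ref{typeI}) shows that each of these points is isolated in $\Sigma$. Hence $\Sigma$ is finite, and the remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{soliton}]
The preceding proof, applied to the trivial $\SU(2)$-bundle over a flat five-torus, yields a flow with a singular point of density less than $1$. Theorem \ref{criterion} provides the soliton $B$. If $G$ is non-abelian, then $\mathfrak g$ contains a copy of $\mathfrak{su}(2)$. The pull-back of $B$ under an orthogonal projection $\R^n\to\R^5$ is then the required soliton on $\R^n\times G$.
\end{proof}

We end by noting the limits of these results. Theorem \ref{stable} asserts the stability of the type of the singularity and of its rate, but not of a particular profile. We do not know whether the soliton of Theorem \ref{soliton} is unique or linearly stable. For $n>5$ the solitons obtained here are cylindrical, and the proof of Theorem \ref{criterion} does not carry over, because Lemma \ref{liouville} relies on the links of cones being four-dimensional.

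\end{document}
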